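\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\widetilde}
\begin{document}

\title{Energy cascade for the Toda flow\\ with quasi-periodic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Sobolev norm of order $s$ of a smooth quasi-periodic solution of the Toda
lattice is shown to be $O(t^{s})$, and $o(t^{s})$ for reflectionless data.
Non-degenerate Anderson localization in a part of the spectrum forces the rate
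$t^{s}$ for every $s>0$: a fixed amount of energy reaches frequencies of order
$t$. For an analytic potential and almost every frequency this gives a
dichotomy: the cascade occurs if and only if the Lyapunov exponent is positive
somewhere on the spectrum.
\end{abstract}

\section{Introduction}

The Toda lattice describes a chain of particles with exponential interaction
between neighbours. In Flaschka's variables it reads
\begin{equation}
\dot a_{n}=a_{n}(b_{n}-b_{n-1}),\qquad
\dot b_{n}=2(a_{n+1}^{2}-a_{n}^{2}),\qquad n\in\Z, \label{toda}
\end{equation}
and it preserves the spectrum of the Jacobi operator
\[
(Hu)_{n}=a_{n+1}u_{n+1}+a_{n}u_{n-1}+b_{n}u_{n}.
\]
The Cauchy problem is by now well understood. Bounded data are treated in
\cite{te}. S. Kotani--J. Xu--S. Zhang \cite{kxz} constructed the flow on a space
containing unbounded ergodic sequences and obtained invariant measures for it
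(see also \cite{zh}). In this article we ask what the flow does to ergodic data
over long times, in the basic case of quasi-periodic data.

The guiding question has been that of P. Deift \cite{de}: do almost periodic data
evolve almost periodically in time? For (\ref{toda}) the answer is affirmative
for reflectionless data with thick spectrum, by V. Vinnikov--P. Yuditskii
\cite{vy} and I. Binder--D. Damanik--M. Luki\'c--T. VandenBoom \cite{bdlv}.
M. Leguil--J. You--Z. Zhao--Q. Zhou \cite{lyzz} applied this to subcritical
analytic potentials. For the KdV equation a program for a counterexample was
proposed in \cite{dlvy}, and counterexamples were constructed with rough data in
\cite{ckv} and with smooth limit-periodic data in \cite{lp}. These works do not
describe the evolution of quasi-periodic data with positive Lyapunov exponent.
We show that such data produce a cascade of energy at the fastest possible rate,
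although the equation is integrable. The best known integrable equation with
unbounded Sobolev orbits is the cubic Szeg\H{o} equation, for which P.
G\'erard--S. Grellier \cite{gg} obtained them for Baire generic data. Here the
data are explicit and the exponent is exact.

We first fix the notation. Let $\alpha\in\R^{d}$, with
$1,\alpha_{1},\dots,\alpha_{d}$ rationally independent. The initial data are
$a_{n}=a(\theta+n\alpha)$, $b_{n}=b(\theta+n\alpha)$, where
$\theta\in\T^{d}=\R^{d}/\Z^{d}$ and
\begin{equation}
\log a(\theta)=r+\xi(\theta)-\xi(\theta-\alpha),\qquad r\in\R,\quad
\xi,b\in C^{\infty}(\T^{d},\R). \label{data}
\end{equation}
If $\alpha$ is Diophantine, every smooth $a>0$ has this form. Let $H=H_{\theta}$
be the Jacobi operator, $\Sigma$ its spectrum, $N$ its density of states measure
and
\[
\gamma(z)=\int\log|z-E|\,N(dE)-r
\]
its Lyapunov exponent. By Kotani theory \cite{ko,si}, $H$ is reflectionless on
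$\Sigma$ exactly when $\gamma=0$ Lebesgue a.e.\ on $\Sigma$.

The solution has the form $(a_{n},b_{n})(t)=q(\theta+n\alpha,t)$ with $q$ smooth
and bounded. With the Fourier coefficients in $\theta$ set
\[
\Vert q(t)\Vert_{(s)}^{2}=\sum_{k\in\Z^{d}}(1+|k|)^{2s}|\widehat q_{k}(t)|^{2}.
\]
The energy $\int(b^{2}+2a^{2})d\theta$ is conserved. We say that the solution
\emph{cascades} if there are $\kappa>0$ and a set
$\mathcal{T}\subset[1,\infty)$ such that
\begin{equation}
\liminf_{T\to\infty}\frac{1}{\log T}\int_{\mathcal{T}\cap[1,T]}\frac{dt}{t}>0,
\qquad
\sum_{\kappa t\le|k|\le t/\kappa}|\widehat q_{k}(t)|^{2}\ge\kappa
\quad\text{for }t\in\mathcal{T}. \label{casc}
\end{equation}
Our localization condition is the following.
\begin{enumerate}
\item[(L)] There is a Borel set $S\subset\{E\in\R;\ \gamma(E)>0\}$ such that, for
a.e.\ $\theta$, the range of $1_{S}(H_{\theta})$ is spanned by exponentially
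decaying eigenvectors. For $\theta$ in a set of positive measure one of these
eigenvectors satisfies $((\nabla_{\theta}H_{\theta})\psi,\psi)\neq0$.
\end{enumerate}
The second requirement says that the eigenvalues move with the phase.

\begin{theorem}
\label{t1}For initial data (\ref{data}) and any $s>0$ the following hold.\newline
(i) $\Vert q(t)\Vert_{(s)}\le C_{s}(1+t)^{s}$ for $t\ge0$.\newline
(ii) If $\gamma=0$ Lebesgue a.e.\ on $\Sigma$, then
$\Vert q(t)\Vert_{(s)}=o(t^{s})$ as $t\to\infty$.\newline
(iii) If (L) holds, the solution cascades. In particular
$\Vert q(t)\Vert_{(s)}\asymp t^{s}$ on $\mathcal{T}$, and the orbit is not
relatively compact in $L^{2}(\T^{d})$.
\end{theorem}

For analytic potentials with one frequency, (ii) and (iii) exhaust all cases.

\begin{theorem}
\label{t2}Let $d=1$, $a=1$, and let $b$ be real analytic. For a.e.\ $\alpha$ the
following are equivalent.\newline
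(a) $\gamma>0$ at some point of $\Sigma$.\newline
(b) The solution cascades.\newline
(c) $\limsup_{t\to\infty}t^{-s}\Vert q(t)\Vert_{(s)}>0$ for some $s>0$.\newline
(d) $H$ is not reflectionless on $\Sigma$.
\end{theorem}

As in \cite{bdlv,lyzz}, almost periodicity in time refers to the solution as a
function of $t$ with values in $\ell^{\infty}(\Z)^{2}$. Following A. Avila
\cite{av}, an energy $E\in\Sigma$ with $\gamma(E)=0$ is called subcritical if
the exponent remains $0$ under small imaginary shifts of $\theta$, and critical
otherwise. He proved that a typical analytic potential has no critical energy.

\begin{corollary}
\label{c1}(i) In Theorem \ref{t2}, for a.e.\ $\alpha$ for which there is no
critical energy, the solution is almost periodic in time if and only if
$\gamma=0$ on $\Sigma$.\newline
(ii) Let $a=1$, $b(\theta)=2\lambda\cos2\pi\theta$ with $\lambda>0$, and let
$\alpha$ be Diophantine. The solution cascades if and only if $\lambda>1$. It is
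almost periodic in time for $\lambda<1$, and it is not for $\lambda>1$.
\end{corollary}

The affirmative parts on almost periodicity are due to \cite{lyzz}. We do not
decide almost periodicity in the critical case, or that of a single coordinate
$b_{n}(t)$. We also do not know whether (\ref{casc}) holds for all large $t$.

The cascade can be explained as follows. A localized eigenvector with eigenvalue
$E$ travels like a soliton, with a velocity depending on $E$. A change of
$\theta$ by $1/t$ changes $E$ by order $1/t$, hence it displaces the soliton by
order $1$ at time $t$. The difficulty is that the solitons form a dense gas. The
soliton meets about $t$ others, which might cancel the displacement or spread the
eigenvector out. We solve the linearized equation exactly in Section 2. In
Section 3 we relate the velocity to the Lyapunov exponent. In Section 4 we show
that solitons whose eigenvalues move in opposite directions neither stick
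together nor gather in separate regions.

Several ideas come from elsewhere. The relation $\eta=v\gamma$ of Lemma
\ref{l3} is the equation for the effective velocity of a soliton gas
\cite{el,sp}. It was justified for independent random data by A. Aggarwal
\cite{ag} and A. Aggarwal--M. Nicoletti \cite{an}. The use of Jacobians to
identify limit states follows compensated compactness \cite{ta}, and
(\ref{mor}) is a lattice analogue of the bilinear virial identities of
\cite{pv}. The Toda flow on covariant operators was studied by O. Knill
\cite{kn}.

\section{Linearized flow}

For a matrix $X$ on $\Z$ let $\Pi X$ be its diagonal part, and let $X^{\sharp}$
be its strictly upper part minus its strictly lower part. For a Jacobi operator
with $\Vert H\Vert\le M$ the solution of (\ref{toda}) is (\cite{te}, Chapter 12)
\[
H(t)=U_{t}HU_{t}^{\ast},\qquad\dot U_{t}=BU_{t},\qquad U_{0}=1,\qquad
B=H(t)^{\sharp}.
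\]
For any bounded $X$ we write $X(t)=U_{t}XU_{t}^{\ast}$. A \emph{charge} is a
bounded real symmetric operator commuting with $H$.

A bounded measurable family $X=X_{\theta}$ is \emph{covariant} if
$(X_{\theta+\alpha})_{mn}=(X_{\theta})_{m+1,n+1}$. These families form a von
Neumann algebra with trace $\tau(X)=\int(X_{\theta})_{00}\,d\theta$ and norms
$\Vert X\Vert_{p}=\tau(|X|^{p})^{1/p}$. The map $\Pi$ is a contraction on each
$L^{p}(\tau)$. The map $\sharp$ is a contraction on $L^{2}(\tau)$, and it is
bounded on $L^{p}(\tau)$ for $1<p<\infty$ by the noncommutative Riesz theorem
\cite{ra}. For a covariant charge define a measure $N_{X}$ by
$\int f\,dN_{X}=\tau(f(H)X)$, so that $N_{1}=N$.

\subsection{An exact formula}

For data (\ref{data}), $q$ and $U_{t}$ are smooth in $\theta$, since their
derivatives solve linear equations with bounded coefficients. Let $\partial$ be
one of the $\partial/\partial\theta_{i}$, and set
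\[
V=\partial H,\qquad A_{t}=(\partial U_{t})U_{t}^{\ast},\qquad
\Theta_{t}=w_{t}+A_{t}^{\sharp},
\]
where $w_{t}$ is the diagonal matrix with entries
$\partial\xi(\theta+n\alpha)+\int_{0}^{t}\partial b_{n}\,ds$. Here $A_{t}$ is
antisymmetric, $\Theta_{t}$ is symmetric, and $A_{t}=\Theta_{t}^{\sharp}$.

\begin{lemma}
\label{l1}It holds that $[\Theta_{t},H(t)]=-V(t)^{\sharp}$ and
\begin{gather}
U_{t}^{\ast}\Theta_{t}U_{t}=w_{0}+\int_{0}^{t}U_{s}^{\ast}\,\Pi V(s)\,U_{s}\,ds,
\label{duh}\\
\partial a_{n}=a_{n}\left((\Theta_{t})_{nn}-(\Theta_{t})_{n-1,n-1}\right),\qquad
\partial b_{n}=V(t)_{nn}+[B,\Theta_{t}]_{nn}. \label{der}
\end{gather}
In particular $\Vert\Theta_{t}\Vert\le C(1+t)$.
\end{lemma}

\begin{proof}
From the definitions and (\ref{toda}) we have
\begin{gather*}
\partial(H(t))=V(t)+[A,H(t)],\qquad\dot A=\partial B+[B,A],\\
\dot w=\Pi\partial(H(t)),\qquad
\partial a_{n}=a_{n}(w_{nn}-w_{n-1,n-1}).
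\end{gather*}
The last identity says $[B,w]=(\partial B)^{\sharp}$. Let $Z$ be antisymmetric.
An entry of $[B,Z]$ above the diagonal involves only entries of $Z$ on or above
the diagonal. The $(n,n)$ entries of $[B,Z^{\sharp}]$ and of $[Z,H(t)]$ both
equal $2a_{n+1}Z_{n,n+1}-2a_{n}Z_{n-1,n}$. Hence
\begin{equation}
[B,Z^{\sharp}]=[B,Z]^{\sharp}+\Pi[Z,H(t)]. \label{sharp}
\end{equation}
Taking $Z=A$ gives (\ref{der}) and
\[
\dot\Theta=[B,\Theta]+\Pi\left(\partial(H(t))-[A,H(t)]\right)
=[B,\Theta]+\Pi V(t).
\]
Integration in $L^{2}(\tau)$ yields (\ref{duh}). Finally, for $m<n$ the $(m,n)$
entry of $[\Theta,H(t)]$ is that of $[A,H(t)]-\partial(H(t))=-V(t)$.
\end{proof}

\subsection{The part of $V$ commuting with $H$}

By the mean ergodic theorem the limit
\[
D=\lim_{L\to\infty}\frac{1}{2L}\int_{-L}^{L}e^{isH}Ve^{-isH}ds
\]
exists in $L^{2}(\tau)$. It is a covariant charge. Eigenvalues of $H$ are simple,
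so $D\psi=(V\psi,\psi)\psi$ for every normalized eigenvector $\psi$. Let
$D_{\pm}\ge0$ be the positive and negative parts of $D$.

\begin{lemma}
\label{l2}(i) $T^{-1}\int_{0}^{T}\Vert\Pi(V-D)(t)\Vert_{2}^{2}\,dt\to0$ as
$T\to\infty$.\newline
(ii) $N_{D_{+}}=N_{D_{-}}=m(E)dE$ with some $m\in L^{1}(\R)$.
\end{lemma}

\begin{proof}
$V-D$ is a limit in $L^{2}(\tau)$ of commutators $Y=[Z,H]$ with $Z$ covariant and
antisymmetric. By (\ref{sharp}) the derivative of
$U_{t}^{\ast}Z(t)^{\sharp}U_{t}$ is $-U_{t}^{\ast}\,\Pi Y(t)\,U_{t}$. Pairing
with $Y$ gives
$\int_{0}^{T}\Vert\Pi Y(t)\Vert_{2}^{2}dt\le2\Vert Y\Vert_{2}\Vert Z\Vert_{2}$,
which proves (i).

For a polynomial $F$ we have
$\tau(F'(H)D)=\tau(F'(H)V)=\tau(\partial F(H))=0$, so $N_{D}=0$. Left and right
multiplication by $H$ are commuting self-adjoint operators on $L^{2}(\tau)$. Let
$F^{[1]}$ be the function $(F(E)-F(E'))/(E-E')$ of these two operators. For a
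covariant band matrix $Y$ with smooth entries,
\[
\tau(Y\,F^{[1]}V)=-\tau((\partial Y)F(H))
\]
holds for polynomials, and hence for all $F\in C^{1}$. Let $J$ be a compact null
set. Choose $F_{k}$ with $0\le F_{k}'\le1$, $F_{k}'\to1_{J}$ pointwise and
$F_{k}\to0$ uniformly. The difference quotients tend boundedly to the indicator
of $\{E=E'\in J\}$. Thus $\tau(Y1_{J}(H)D)=0$ for a dense set of $Y$. Therefore
$1_{J}(H)D=0$, and (ii) follows.
\end{proof}

\section{Effective velocity}

In the first two subsections $H(t)$ is any solution with $a_{n}>0$ and
$\Vert H\Vert\le M$. The results will be applied both to the quasi-periodic
solution and to its limit states.

\subsection{Height functions}

Set $\rho_{X}(n,t)=X(t)_{nn}$ and $j_{X}(n,t)=2a_{n}(t)X(t)_{n-1,n}$. For real
symmetric $X$,
\[
\dot\rho_{X}(n)=j_{X}(n+1)-j_{X}(n),\qquad
\tfrac12\left(j_{X}(n)+j_{X}(n+1)\right)=\rho_{HX}(n)-b_{n}\rho_{X}(n).
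\]
By the first identity and (\ref{toda}) there are functions $h_{X}(x,t)$ and
$Q(x,t)$, vanishing at the origin and linear in $x$ between integers, such that
\[
\begin{array}{ll}
h_{X}(n+1,t)-h_{X}(n,t)=\rho_{X}(n,t), & \partial_{t}h_{X}(n,t)=j_{X}(n,t),\\
Q(n,t)-Q(n-1,t)=\log a_{n}(t), & \partial_{t}Q(n,t)=b_{n}(t).
\end{array}
\]
With $\{F,G\}=F_{x}G_{t}-F_{t}G_{x}$ the second identity gives
\begin{equation}
\int_{n}^{n+1}\{h_{X},h_{Y}\}\,dx=(\rho_{X}\rho_{HY}-\rho_{HX}\rho_{Y})(n,t).
\label{jac}
\end{equation}
For a charge $X$ define a measure $\rho_{X}(dE)$ at each $(n,t)$ by
$\int f\,\rho_{X}(dE)=\rho_{f(H)X}$. For two charges the right side of
(\ref{jac}) is $\iint(E'-E)\rho_{X}(dE)\rho_{Y}(dE')$.

Write $F^{T}(x,t)=T^{-1}F(Tx,Tt)$. The functions $h_{X}^{T}$ have Lipschitz
constants at most $C\Vert X\Vert$. We shall use the \emph{weak continuity of
Jacobians}: if uniformly Lipschitz $F_{k},G_{k}$ converge locally uniformly to
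$F,G$, then $\{F_{k},G_{k}\}\to\{F,G\}$ weakly$^{\ast}$ in $L^{\infty}$. This is
immediate from $\{F,G\}=(FG_{t})_{x}-(FG_{x})_{t}$.

\subsection{Homogeneous solutions}

We call a solution \emph{homogeneous} if there are a probability measure $\nu$, a
function $v$ with $|v|\le2M$ $\nu$-a.e., and numbers $r,\bar b$ such that for
every continuous $f$
\begin{equation}
h_{f(H)}^{T}(x,t)\to\int(x+tv)f\,d\nu,\qquad Q^{T}(x,t)\to rx+\bar bt
\label{hom}
\end{equation}
as $T\to\infty$, locally uniformly on $\R\times[0,\infty)$. Since $j_{1}=0$, we
have $\int v\,d\nu=0$. Set
\[
\gamma(z)=\int\log|z-E|\,d\nu-r,\qquad
\eta(z)=\int\log|z-E|\,v\,d\nu+\operatorname{Re}z-\bar b.
\]

\begin{lemma}
\label{l3}Assume (\ref{hom}) at least for $t=0,1$ and along a sequence of $T$.
Then $\gamma\ge0$, $\nu$ has no atoms, and $\eta$ is bounded on each bounded set
by a constant depending only on the set and on $M$. The function
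$|\eta-s\gamma|$ is subharmonic as a distribution for every $s\in\R$, and
\begin{equation}
\eta=v\gamma\qquad\nu\text{-a.e.} \label{dress}
\end{equation}
Moreover $v$ is determined $\nu$-a.e.\ by $\nu$ and $r$.
\end{lemma}

\begin{proof}
We use Lemma \ref{la1} of the Appendix. Since $\psi^{+}$ decays at $+\infty$, it
gives $\gamma\ge0$ off $\R$, hence everywhere by upper semicontinuity. So $\nu$
has finite logarithmic energy and no atoms. The functions $\gamma,\eta$ lie in
$W_{loc}^{1,2}(\C)$, are quasi-continuous, and equal their vertical limits at
every real point.

Set $u=\eta-s\gamma$, so that $\Delta u=2\pi(v-s)\nu$. By Lemma \ref{la1} the
subharmonic functions $T^{-1}\log^{+}|\Phi([-sT],T;z)|$ are locally uniformly
bounded and converge to $|u(z)|$ off $\R$. Thus $\Delta|u|\ge0$. The case $s=0$
gives the bound on $\eta$. For a test function $\phi\ge0$,
\[
0\le-\int\nabla|u|\cdot\nabla(\phi u^{+})=-\int\nabla u\cdot\nabla(\phi u^{+})
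=2\pi\int\phi u^{+}(v-s)\,d\nu,
\]
and in the same way $\int\phi u^{-}(v-s)d\nu\le0$. Hence
$(\eta-s\gamma)(v-s)\ge0$ $\nu$-a.e.\ for all rational $s$. Letting $s$ tend to
$v(E)$ from both sides gives (\ref{dress}).

If $g$ is the difference of two such functions $v$ with the same $\nu$ and $r$,
then $\int g\,d\nu=0$, and (\ref{dress}) yields
\[
\int\gamma g^{2}d\nu=\iint\log|E-E'|\,g(E)g(E')\,\nu(dE)\nu(dE').
\]
The right side is negative unless $g\nu=0$.
\end{proof}

We say that a charge $X$ \emph{has density} $\nu_{X}$ if
$h_{f(H)X}^{T}(x,0)\to x\int f\,d\nu_{X}$ for all $x$ and all continuous $f$. Set
\[
K(E,E')=\frac{v(E')-v(E)}{E'-E},\qquad c(E)=1-\int K(E,E')\,\nu(dE').
\]
Measures on the diagonal of $\R^{2}$ are identified with measures on $\R$.

\begin{lemma}
\label{l4}For a homogeneous solution $v$ has a nondecreasing version, and
$c\ge0$ $\nu$-a.e. If the charges $X,Y$ have densities, then
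\begin{equation}
h_{X}^{T}(x,t)\to\int(x+tv)\,d\nu_{X}. \label{lin}
\end{equation}
Any weak limit of the averages of $\rho_{X}(dE)\rho_{Y}(dE')$ over
$0\le n,t\le T$ has the form
\begin{equation}
K\,\nu_{X}\otimes\nu_{Y}+\delta_{X,Y},\qquad\delta_{X,1}=c\,\nu_{X},
\label{corr}
\end{equation}
where $\delta_{X,Y}$ is carried by the diagonal. The averages of
$b_{n}\rho_{X}-j_{X}\log a_{n}$ converge to $\int(\bar b-rv)\,d\nu_{X}$.
\end{lemma}

\begin{proof}
First let $X\ge0$ be supported by the spectral subspace of $[E_{1},E_{2}]$, and
let $h$ be a limit point of $h_{X}^{T}$. From
$|j_{X}(n)|\le M(\rho_{X}(n-1)+\rho_{X}(n))$ we get $|h_{t}|\le2Mh_{x}$. If
$g\ge0$ is continuous and supported in $[E_{2},\infty)$, then (\ref{jac}) is
nonnegative for $Y=g(H)$. Weak continuity of Jacobians gives
\[
h_{t}\int g\,d\nu\le h_{x}\int vg\,d\nu.
\]
The reverse inequality holds if $g$ is supported in $(-\infty,E_{1}]$. Taking
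$X=f(H)$ shows that $v$ has a nondecreasing version.

Let $v^{+}$ be the $\nu$-essential infimum of $v$ on $(E_{2},\infty)$ and $v^{-}$
its essential supremum on $(-\infty,E_{1})$, with the values $\pm2M$ on null
sets. Then $v^{-}h_{x}\le h_{t}\le v^{+}h_{x}$. Integration along straight lines
gives
\[
(x+tv^{-})\nu_{X}(\R)\le h(x,t)\le(x+tv^{+})\nu_{X}(\R).
\]
For general $X\ge0$ apply this to $f_{i}(H)X$, where $\{f_{i}\}$ is a continuous
partition of unity, and let the mesh tend to $0$. Since $\nu$ has no atoms,
$v^{\pm}\to v$ $\nu$-a.e., and (\ref{lin}) follows. Adding a constant to $X$
removes the assumption $X\ge0$.

Apply (\ref{jac}), (\ref{lin}) and weak continuity to $f(H)X$ and $g(H)Y$. This
identifies the limit in (\ref{corr}) off the diagonal. For $Y=1$ the first
marginal of the limit is $\nu_{X}$, so $\delta_{X,1}=c\nu_{X}$. In particular
$c\nu=\delta_{1,1}\ge0$.

Finally, $\widehat Q_{n}=Q(n,t)-rn-\bar bt$ is $o(T)$ on the box, and
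\[
(b_{n}-\bar b)\rho_{X}(n)-(\log a_{n}-r)j_{X}(n)
=\partial_{t}(\widehat Q_{n}\rho_{X}(n))
-\widehat Q_{n}j_{X}(n+1)+\widehat Q_{n-1}j_{X}(n).
\]
Averaging this identity and using (\ref{lin}) proves the last statement.
\end{proof}

The next lemma connects the diagonal part with the Lyapunov exponent.

\begin{lemma}
\label{l5}For a homogeneous solution $v$ has a version which is nondecreasing on
$\R$ and satisfies $\eta=v\gamma$ everywhere on $\R$. For $\nu$-a.e.\ $E$,
either $c(E)=\gamma(E)=0$, or
\begin{equation}
c(E)>0\quad\text{and}\quad v'(E)=c(E)/\gamma(E)\in(0,\infty]. \label{cg}
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $u=\eta-s\gamma$. Suppose $\Omega$ is a bounded component of
$\{u>0\}\cap\C_{+}$, and let $\phi$ be the even extension of $u1_{\Omega}$. Then
$\phi\in W^{1,2}$ has compact support and $0\le\phi\le u^{+}$. By (\ref{dress})
\[
\int|\nabla\phi|^{2}=\int\nabla u\cdot\nabla\phi=-2\pi\int\phi\,(v-s)\,d\nu\le0,
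\]
which is absurd. Likewise $\{u<0\}\cap\C_{+}$ has no bounded component.

On a large half circle $u$ changes sign exactly once, and it is positive on the
right. If $u(E)>0$ at a real $E$, there is therefore an arc in
$\{u>0\}\cap\C_{+}$ from $E$ to the right part of the half circle. To the right
of this arc $u\ge0$, since otherwise $\{u<0\}\cap\C_{+}$ would have a bounded
component. So $u=|u|$ is subharmonic near $(E,\infty)$. We have shown
\[
u(E)>0\ \Longrightarrow\ u\ge0\text{ on }(E,\infty),\text{ and }
v\ge s\ \ \nu\text{-a.e.\ on }(E,\infty),
\]
and the symmetric statement holds if $u(E)<0$. Letting $s\to\pm\infty$ shows
$\eta=0$ where $\gamma=0$. Using all rational $s$, we see that $\eta/\gamma$ on
$\{\gamma>0\}$ and $v$ outside a $\nu$-null set are restrictions of one
nondecreasing function. This is the required version.

\textbf{Step 2.} Fix $E$ with $c(E)\ge0$ and take $s=v(E)$. Then $u(E)=0$, and
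dividing $u(E')-u(E)$ by $E'-E$ gives
\[
\gamma(E')K(E,E')-c(E)=\int\left(1+\frac{\log|1-y|}{y}\right)K(E,x)\,\nu(dx),
\qquad y=\frac{E'-E}{x-E}.
\]
The mean of the absolute value of the bracket over $|y|\le L$ is bounded in $L$
and tends to $0$ with $L$. By dominated convergence $\gamma(E')K(E,E')\to c(E)$
in the mean over $|E'-E|\le\varepsilon$ as $\varepsilon\to0$. Similarly
$\gamma(E')\to\gamma(E)$ in the mean, because $\log|x-E|$ is $\nu$-integrable.
Unless $c(E)=\gamma(E)=0$, the function $v$ thus has the approximate derivative
$c(E)/\gamma(E)$ at $E$. For a monotone function this is the ordinary derivative.

\textbf{Step 3.} Suppose $c=0<\gamma$ on a set of positive $\nu$-measure. Then
$v'=0$ there, so this set has a subset $F$ with $\nu(F)>0$ and $K\le1/2$ on
$F\times F$. Let $\mu$ be a limit (\ref{corr}) for $X=Y=1$. The Schwarz
inequality gives $\int f\otimes f\,d\mu\ge(\int f\,d\nu)^{2}$ for continuous $f$.
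This extends to $f=1_{F}$, as both marginals of $\mu$ are $\nu$. But
(\ref{corr}) gives $\mu(F\times F)\le\nu(F)^{2}/2$, a contradiction.
\end{proof}

\subsection{Quasi-periodic solutions}

\begin{proposition}
\label{p1}For every $\theta$ the solution with data (\ref{data}) is homogeneous,
with $\nu=N$ and with $v$ independent of $\theta$.
\end{proposition}

\begin{proof}
Let $f$ be a polynomial and $P$ the projection onto the sites $n<0$. Since
$\frac{d}{dt}U_{t}^{\ast}PU_{t}=U_{t}^{\ast}[P,B]U_{t}$ has trace norm at most
$2M$,
\[
J(\theta,t)\equiv h_{f(H)}(0,t)=\tr\left((U_{t}^{\ast}PU_{t}-P)f(H)\right)
\]
satisfies
\[
\partial J=\tr\left([P,A_{t}]f(H(t))\right)
+\tr\left((U_{t}^{\ast}PU_{t}-P)\,\partial f(H)\right)=O(1+t).
\]
Indeed the first trace involves a bounded number of entries of $\Theta_{t}$.
Moreover $J(\theta+\alpha,t)-J(\theta,t)=\rho_{f(H)}(0,t)-\rho_{f(H)}(0,0)$ is
bounded. So the functions $J(\cdot,t)/t$ are equicontinuous, and their limit
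points are invariant under $\alpha$, hence constant.

The same is true of $Q(0,t)/t$. Its derivative is $(w_{t}-w_{0})_{00}/t=O(1)$. A
limit point $\phi$ satisfies $\phi(\theta)\le\phi(\theta-\alpha)$ because
$a_{0}(t)\le M$, so $\phi$ is invariant. Its value is the conserved quantity
$\bar b=\int b\,d\theta$.

Also $t^{-1}|\int J\,d\theta|\le2M\int|f|\,dN$, so
$t^{-1}\int J\,d\theta=\int fv_{t}\,dN$ with $|v_{t}|\le2M$. At time $0$,
(\ref{hom}) follows from unique ergodicity. Hence every weak limit point $v$ of
$v_{t}$ satisfies the assumption of Lemma \ref{l3}. By the uniqueness stated
there $v_{t}$ converges weakly, which gives (\ref{hom}).
\end{proof}

From now on $v,K,c,\gamma,\eta$ refer to this solution. By Birkhoff's theorem a
covariant charge $X$ has density $N_{X}$ for a.e.\ $\theta$. Since $v'<\infty$
a.e., Lemma \ref{l5} gives
\begin{equation}
cm=\gamma v'm\qquad\text{Lebesgue a.e.} \label{cm}
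\end{equation}

\section{Limit states}

\subsection{Correlation measures}

Let $S$ be the set in (L), or $S=\emptyset$ if (L) is not assumed. For
$R=1,2,\dots$ let $P_{R}$ be the projection onto those normalized eigenvectors
$\psi$ with eigenvalue in $S$ which satisfy $|\psi_{n}|\le Re^{-|n-x|/R}$ for
some $x\in\Z$. The least such $x$ is called the center of $\psi$. The $P_{R}$
are covariant charges increasing to $1_{S}(H)$. Set
\[
\mathcal{X}=\{1,\ D,\ D_{\pm},\ D^{2}\}\cup\{P_{R},\ DP_{R},\ D^{2}P_{R}\}_{R\ge1}.
\]

Let $\langle\cdot\rangle_{T}$ denote the mean over $(\theta,t)$ with respect to
$d\theta$ and to either $dt/T$ on $[0,T]$ (Ces\`aro mean) or $dt/(t\log T)$ on
$[1,T]$ (logarithmic mean). For bounded functions, convergence of the first mean
implies convergence of the second to the same limit. The collection
\[
\left(H(t),\ \{X(t)\}_{X\in\mathcal{X}},\ \Theta_{t}/(1+t)\right)
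\]
takes values in a compact metrizable space, under entrywise convergence. A
\emph{limit state} is a weak limit $\mathbb{P}$ of its laws along a sequence
$T\to\infty$. We keep the letters $H$, $X$ for the coordinates and write $\Theta$
for the last one. Linear relations and positivity pass to the limit; no
multiplicative relation between coordinates will be used.

The Toda flow, acting on all coordinates by conjugation, is continuous on this
space by the uniqueness of bounded solutions. By Lemma \ref{l1}, $\mathbb{P}$ is
invariant under the shift and the flow, and all coordinates are charges a.s.
Since $\int\log a\,d\theta$ is conserved and $a_{n}\le M$, we have
$\E\log a_{0}\ge r$. Let $\E_{\mathcal{I}}$ be the conditional expectation on the
events invariant under both the shift and the flow. By Lemma \ref{la2}, almost
every sample is homogeneous and its coordinates have densities. We mark their
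random parameters by a tilde. The ergodic theorem and (\ref{corr}) give, at
$(n,t)=(0,0)$,
\begin{equation}
\E_{\mathcal{I}}[\rho_{X}\otimes\rho_{Y}]
=\wt K\,\wt\nu_{X}\otimes\wt\nu_{Y}+\wt\delta_{X,Y},\qquad
\wt\delta_{X,1}=\wt c\,\wt\nu_{X} \label{loc}
\end{equation}
for $X,Y\in\mathcal{X}\cup\{\Theta\}$. Set
$\mu^{X,Y}=\E[\rho_{X}\otimes\rho_{Y}]$ and $\delta_{X,Y}=\E\wt\delta_{X,Y}$.

\begin{lemma}
\label{l6}(i) For $X,Y\in\mathcal{X}$,
\[
\mu^{X,Y}=K\,N_{X}\otimes N_{Y}+\delta_{X,Y},\qquad\delta_{X,1}=cN_{X}.
\]
(ii) $\mu^{D,\Theta}$ is carried by the diagonal.\newline
(iii) $\E[\wt K(E,E')\wt\gamma(E)\wt\gamma(E')]\le K(E,E')\gamma(E)\gamma(E')$
for real $E\neq E'$.
\end{lemma}

\begin{proof}
The measure $\mu^{X,Y}$ is the weak limit of
$\mu_{T}^{X,Y}=\langle\rho_{X}\otimes\rho_{Y}\rangle_{T}$. Under
$\int d\theta$ we may also average over $0\le n\le T$. Hence (i) follows from
Proposition \ref{p1} and Lemma \ref{l4}.

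For (ii) let $f,g$ be polynomials, $X=f(H)D$, and let $Y_{t}$ be the symmetric
part of $g(H)U_{t}^{\ast}\Theta_{t}U_{t}/(1+t)$. By (\ref{duh}),
$\Vert Y_{t}-Y_{T}\Vert\le C\varepsilon$ for $T\le t\le(1+\varepsilon)T$. Since
$N_{D}=0$, (\ref{lin}) gives $h_{X}^{T}\to0$. The functions $h_{Y_{T}}^{T}$ are
uniformly Lipschitz. By weak continuity the mean of (\ref{jac}) over $\theta$ and
this time interval tends to $0$ for $Y=Y_{T}$. For $Y=Y_{t}$ it is therefore
$O(\varepsilon)+o(1)$. This shows
$\iint(E'-E)f(E)g(E')\,d\mu^{D,\Theta}=0$.

For (iii) let $E<E'$, $z=E+i\varepsilon$, $z'=E'+i\varepsilon$,
$f=\log|z-\cdot|$ and $g=\log|z'-\cdot|$. For any homogeneous solution, with
$\nu(f)=\int f\,d\nu$,
\begin{align*}
\gamma(z)\eta(z')-\eta(z)\gamma(z')
={}&\left[\nu(f)\nu(vg)-\nu(vf)\nu(g)\right]
+\nu\left((\bar b-rv)(g-f)\right)\\
&+\nu(E'f-Eg)-r(E'-E).
\end{align*}
By Lemma \ref{l4} each of the first three terms is the space-time average of a
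bounded continuous function of $H$. (Note that $j_{X}\log a_{n}$ contains the
factor $a_{n}\log a_{n}$.) Hence their expectations under $\mathbb{P}$ equal
their values for the quasi-periodic solution. For the last term we have
$\E\wt r\ge r$. Thus
\[
\E[\wt\gamma(z)\wt\eta(z')-\wt\eta(z)\wt\gamma(z')]
\le\gamma(z)\eta(z')-\eta(z)\gamma(z').
\]
Since $|\wt\eta|\le C$ and $0\le\wt\gamma\le C-\wt r$, we may let
$\varepsilon\to0$. Lemma \ref{l5} then gives (iii).
\end{proof}

\subsection{Collisions of localized eigenvectors}

The function $c$ measures the diagonal part of $\mu^{1,1}$. For $\mu^{D,D}$ this
part could be cancelled by overlapping eigenvectors with nearly equal
eigenvalues and opposite signs of $D$. We now exclude this.

\begin{lemma}
\label{l7}Assume (L), and choose $\partial$ so that $N_{D^{2}}(S)>0$. Then every
limit state of the logarithmic means satisfies $\E\rho_{D}^{2}>0$.
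\end{lemma}

\begin{proof}
Fix $R$. Let $\psi,\varphi$ be two of the eigenvectors defining $P_{R}$, with
eigenvalues $E$ and $E+\omega$, $\omega>0$, and with centers at distance $\ell$.
Evolve them by $U_{t}$ and set
\[
I(t)=\sum_{n}\psi_{n}^{2}\varphi_{n}^{2},\qquad
O(t)=\sum_{k<n}\psi_{n}^{2}\varphi_{k}^{2}+\frac12I(t)\in[0,1].
\]
Summation by parts and (\ref{jac}), applied to the two rank one projections, give
\begin{equation}
\dot O=\omega I,\qquad0\le I\le2\min(O,1-O). \label{mor}
\end{equation}
Initially $\min(O,1-O)\le Ce^{-\ell/R}$, where $C$ depends on $R$. By Gronwall's
inequality $I(t)\le Ce^{-\ell/(2R)}$ for $t\le\ell/(4R\omega)$. Since
$\int_{0}^{\infty}I\,dt\le1/\omega$, we obtain for $\omega\le1$
\begin{equation}
\int_{1}^{T}I(t)\frac{dt}{t}\le Ce^{-\ell/(2R)}\log T
+\frac{4R}{\ell}1_{\{0<\ell\le4RT\}}. \label{coll}
\end{equation}

Let $p_{\ell}(\varepsilon)$ be the $\theta$-average of the number of pairs of
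these eigenvectors with centers $0$ and $\ell\in\Z$, whose eigenvalues satisfy
$0<|E-E'|\le\varepsilon$. By Bessel's inequality the number of eigenvectors with
a given center is bounded in terms of $R$. So $p_{\ell}(\varepsilon)\le C$, and
$p_{\ell}(\varepsilon)\to0$ as $\varepsilon\to0$ for each $\ell$. The eigenvalues
with center $0$ have intensity $N_{P_{R}}\le N$. By the ergodic theorem the
Ces\`aro means of $p_{\ell}(\varepsilon)$ in $\ell$ have upper limit at most
$N\otimes N(|E-E'|\le\varepsilon)$, which tends to $0$ with $\varepsilon$. By
covariance and (\ref{coll}),
\[
\mu_{T}^{P_{R},P_{R}}(0<|E-E'|\le\varepsilon)
\le C\sum_{\ell}e^{-|\ell|/(2R)}p_{\ell}(\varepsilon)
+\frac{4R}{\log T}\sum_{0<|\ell|\le4RT}\frac{p_{\ell}(\varepsilon)}{|\ell|}.
\]
This tends to $0$ if first $T\to\infty$ and then $\varepsilon\to0$.

The measures $\mu_{T}^{DP_{R},DP_{R}}$ and $\mu_{T}^{D^{2}P_{R},P_{R}}$ agree on
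the diagonal, and both are dominated by $C\mu_{T}^{P_{R},P_{R}}$. Consequently
\[
\delta_{DP_{R},DP_{R}}=\delta_{D^{2}P_{R},P_{R}}.
\]
The total variation of $\mu_{T}^{X,Y}$ is at most
$\Vert X\Vert_{1}\Vert Y\Vert$ for any covariant charges, and
$\mu_{T}^{f(H)X,f(H)Y}=(f\otimes f)\mu_{T}^{X,Y}$. So we may let $R\to\infty$ and
approximate $1_{S}$ by continuous functions in $L^{1}(N)$. The result is
\[
\delta_{D,D}(S)=\delta_{D^{2},1}(S)=\int_{S}c\,dN_{D^{2}},
\]
which is positive by Lemma \ref{l5}. Since $N_{D}=0$, Lemma \ref{l6} gives
$\mu^{D,D}=\delta_{D,D}$. This is a nonnegative measure of total mass
$\E\rho_{D}^{2}$.
\end{proof}

\subsection{Local densities of $D_{+}$ and $D_{-}$}

By Lemma \ref{l2} the charges $D_{\pm}$ have the same density on average. We show
that their densities agree in almost every sample, wherever $\wt c>0$.

\begin{lemma}
\label{l8}In every limit state $\wt c\,\wt\nu_{D}=0$ a.s.
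\end{lemma}

\begin{proof}
Let $X=D_{+}$ or $D_{-}$, and let $\sigma$ be the restriction of $\wt\nu_{X}$ to
$\{\wt c>0\}$. By (\ref{cg}), $\wt v'>0$ $\sigma$-a.e. Comparing (\ref{loc}) with
Lemma \ref{l6}(i) off the diagonal, we get for a Borel set $F$
\[
\E\int_{F}\sigma(dE)\frac{1}{2\varepsilon}\int_{|E'-E|<\varepsilon}\wt K\,\sigma(dE')
\le\int_{F}m(E)\,dE\,\frac{1}{2\varepsilon}\int_{|E'-E|<\varepsilon}K\,m(E')\,dE'.
\]
For a.e.\ $E$ the inner mean on the right converges to $v'(E)m(E)$. Take $F$ on
which this convergence is uniform; countably many such sets cover almost all of
$\R$. The derivative of $\sigma$ is infinite a.e.\ with respect to its singular
part. So Fatou's lemma shows that $\sigma$ is a.s.\ absolutely continuous on
$F$. As $\E\sigma\le m\,dE$, it follows that $\sigma=\wt m\,dE$ a.s. Fatou's
lemma also gives the first of the three relations
\[
\E[\wt v'\,\wt m^{2}]\le v'm^{2},\qquad
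\E[\wt v'\,\wt\gamma^{2}]\le v'\gamma^{2},\qquad
\E[\wt v'\,\wt\gamma\,\wt m]=v'\gamma m,
\]
valid for a.e.\ $E$. The second follows in the same way from Lemma
\ref{l6}(iii). For the third, (\ref{cg}) gives
\begin{equation}
\wt c\,\wt\nu_{X}=\wt v'\,\wt\gamma\,\wt m\,dE, \label{cx}
\end{equation}
and the expectation of the left side is $cN_{X}=v'\gamma m\,dE$, by Lemma
\ref{l6}(i) and (\ref{cm}).

The three relations imply
\[
\E\left[\wt v'\,(\gamma\wt m-m\wt\gamma)^{2}\right]\le0.
\]
Therefore (\ref{cx}) equals $\wt v'\wt\gamma^{2}\gamma^{-1}m\,dE$ on
$\{\gamma>0\}$. On $\{\gamma=0\}$ it vanishes, by the third relation. This
expression is the same for $D_{+}$ and $D_{-}$.
\end{proof}

\section{Proof of Theorems}

\subsection{Proof of Theorem \ref{t1}}

(i) We show by induction on $k$ that
$\Vert\partial^{k}U_{t}\Vert_{p}\le C_{k,p}(1+t)^{k}$ for all $1<p<\infty$. The
case $k=0$ is clear. Assume the bound up to order $k$. Then (\ref{duh}) and
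H\"older's inequality give $\Vert\partial^{i}\Theta_{t}\Vert_{p}\le C(1+t)^{i+1}$
for $i\le k$. The same holds for $A_{t}=\Theta_{t}^{\sharp}$, and
$\partial^{k+1}U_{t}=\partial^{k}(A_{t}U_{t})$ completes the induction. Hence
$\Vert\partial^{k}(H(t))\Vert_{2}\le C(1+t)^{k}$ for each coordinate derivative.
This is (i) for integer $s$, and interpolation gives the rest.

(ii) By (\ref{cm}), $cm=0$ a.e. In any limit state of the Ces\`aro means, Lemma
\ref{l6}(i) gives
\[
\E\rho_{D}^{2}=\delta_{D,D}(\R)
\le\Vert D\Vert\,(\delta_{D_{+},1}+\delta_{D_{-},1})(\R)
=2\Vert D\Vert\int cm\,dE=0.
\]
With Lemma \ref{l2}(i) we get
$\int_{0}^{T}\Vert\Pi V(t)\Vert_{2}\,dt=o(T)$. Then
$\Vert\Theta_{t}\Vert_{2}=o(t)$ by (\ref{duh}), and
$\Vert q(t)\Vert_{(1)}=o(t)$ by (\ref{der}). Interpolation with (i) and with the
boundedness of $q$ proves (ii).

(iii) We use logarithmic means and the derivative $\partial$ of Lemma \ref{l7}.
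The main point is
\begin{equation}
\liminf_{T\to\infty}\left\langle t^{-2}|\partial q|^{2}\right\rangle_{T}>0.
\label{main}
\end{equation}
Suppose not, and take a limit state along a sequence on which this mean tends to
$0$. We compute $\E[\rho_{D}\rho_{\Theta}]$ in two ways.

By (\ref{duh}),
\[
\frac{d}{dt}\Vert\Theta_{t}\Vert_{2}^{2}=2\tau(\Theta_{t}\,\Pi V(t)),\qquad
\frac{d}{dt}\tau(\Theta_{t}V(t))=\Vert\Pi V(t)\Vert_{2}^{2}.
\]
Integrating by parts against $t^{-2}$ and $t^{-1}$ respectively, we find
\begin{align*}
\left\langle t^{-1}(\Theta_{t})_{00}V(t)_{00}\right\rangle_{T}
&=\left\langle t^{-2}\Vert\Theta_{t}\Vert_{2}^{2}\right\rangle_{T}+o(1),\\
\left\langle V(t)_{00}^{2}\right\rangle_{T}
&\le\Vert V\Vert_{2}\left\langle t^{-2}\Vert\Theta_{t}\Vert_{2}^{2}\right\rangle_{T}^{1/2}+o(1).
\end{align*}
By Lemma \ref{l2}(i) we may replace $V(t)_{00}$ by $D(t)_{00}$ on the left. Lemma
\ref{l7} then yields
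\begin{equation}
\E[\rho_{D}\rho_{\Theta}]\ge\Vert V\Vert_{2}^{-2}\left(\E\rho_{D}^{2}\right)^{2}>0.
\label{pos}
\end{equation}

On the other hand, our assumption and (\ref{der}) give
$a_{0}(\Theta_{00}-\Theta_{-1,-1})=0$ and $[B,\Theta]_{00}=0$ a.s. Since
$a_{0}>0$, the variable $\Theta_{00}$ is invariant under the shift and the flow.
The first marginal of (\ref{loc}) for $Y=\Theta$ is therefore
$\Theta_{00}\wt\nu_{X}$, so
\[
\wt\delta_{X,\Theta}=\phi\,\wt\nu_{X},\qquad
\phi(E)=\Theta_{00}-\int\wt K(E,E')\,\wt\nu_{\Theta}(dE').
\]
The function $\phi$ does not depend on $X$. Taking $X=1$ gives
$\phi\wt\nu=\wt c\,\wt\nu_{\Theta}$, so $\phi=0$ $\wt\nu$-a.e.\ on
$\{\wt c=0\}$. By Lemma \ref{l8} this set carries $\wt\nu_{D}$. Hence
$\wt\delta_{D,\Theta}=0$. Together with Lemma \ref{l6}(ii) this shows
$\mu^{D,\Theta}=0$, which contradicts (\ref{pos}). Thus (\ref{main}) holds.

By (\ref{main}) and (i) there is $\kappa_{1}>0$ such that
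$\Vert q(t)\Vert_{(1)}\ge\kappa_{1}t$ on a set $\mathcal{T}$ of positive lower
logarithmic density. For large $t$ the frequencies $|k|<\kappa t$ and
$|k|>t/\kappa$ contribute at most $C\kappa^{2}t^{2}$ to
$\Vert q(t)\Vert_{(1)}^{2}$, by the bounds on $\Vert q\Vert_{(0)}$ and
$\Vert q\Vert_{(2)}$. For small $\kappa$ the remaining frequencies therefore
carry mass at least $\kappa^{2}\kappa_{1}^{2}/8$. Decreasing $\kappa$ and
removing a bounded part of $\mathcal{T}$ gives (\ref{casc}). The other assertions
of (iii) follow from (\ref{casc}) and (i).

\subsection{Proof of Theorem \ref{t2} and Corollary \ref{c1}}

For one frequency the second requirement of (L) can be read off from $N$.

\begin{lemma}
\label{l9}Let $d=1$. If $S$ satisfies the first requirement of (L) and $N|_{S}$
is not singular, then (L) holds.
\end{lemma}

\begin{proof}
Suppose that $(V\psi,\psi)=0$ for a.e.\ $\theta$ and all eigenvectors in
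question. Enumerate the eigenpairs measurably. By Lusin's theorem they are given,
up to a null set of $\theta$, by countably many continuous maps
$\theta\mapsto(E(\theta),\psi_{\theta})\in S\times\ell^{2}$ on compact sets, on
which $(V\psi_{\theta},\psi_{\theta})=0$. On each of these sets
\[
(E(\theta')-E(\theta))\,(\psi_{\theta},\psi_{\theta'})
=((H_{\theta'}-H_{\theta})\psi_{\theta},\psi_{\theta'})=o(|\theta'-\theta|)
\]
uniformly. So the image of $E(\cdot)$ is a null set. The union of these images
carries $N|_{S}$, contrary to the assumption.
\end{proof}

For $a=1$ and real analytic $b$ we use the following known results.
\begin{enumerate}
\item $\gamma$ is continuous in $(\alpha,E)$ at every irrational $\alpha$
\cite{bj}.
\item For a.e.\ $\alpha$ and a.e.\ $\theta$, the spectrum of $H_{\theta}$ in
$\{\gamma>0\}$ is pure point with exponentially decaying eigenvectors
(\cite{bg}; \cite{bo}, Chapter 10).
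\item For a.e.\ $\alpha$, $N$ is absolutely continuous on $\{\gamma>0\}$
\cite{gs,gs2}.
\item If $\alpha$ is Diophantine and all energies in $\Sigma$ are subcritical,
the solution is almost periodic in time. This includes
$b=2\lambda\cos2\pi\theta$ with $0<\lambda<1$ \cite{lyzz}.
\end{enumerate}
The second and third results are proved locally in $(\alpha,E)$. The first result
and a countable covering give the form stated here.

Assume (a). The set $S=\{\gamma>0\}$ is open and meets the support $\Sigma$ of
$N$, so $N(S)>0$. By Lemma \ref{l9} condition (L) holds, and Theorem
\ref{t1}(iii) gives (b). Clearly (b) implies (c). Theorem \ref{t1}(ii) shows that
(c) implies (d), and (d) implies (a) by Kotani theory. This proves Theorem
\ref{t2}.

The $\ell^{\infty}$ norm of a quasi-periodic sequence is the supremum norm on the
torus. So a solution which is almost periodic in time has a relatively compact
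orbit in $L^{2}(\T)$, and it cannot cascade. With the fourth result this proves
Corollary \ref{c1}(i).

For the almost Mathieu operator $\gamma=\max(0,\log\lambda)$ on $\Sigma$
\cite{bj}. If $\lambda\le1$, Theorem \ref{t1}(ii) excludes a cascade. If
$\lambda>1$ and $\alpha$ is Diophantine, then for a.e.\ $\theta$ there is a basis
of exponentially decaying eigenvectors \cite{ji}, and $N$ is absolutely
continuous \cite{ad}. Lemma \ref{l9} and Theorem \ref{t1}(iii) show that the
solution cascades. The statements on almost periodicity follow as in (i).

\section{Appendix}

\subsection{Thouless formula in space and time}

Let $H(t)$ be a solution with $a_{n}>0$ and $\Vert H\Vert\le M$. The equations
\[
H(t)\psi=z\psi,\qquad\dot\psi=B\psi
\]
are compatible, Wronskians of their solutions are constant, and Weyl solutions
remain Weyl solutions (\cite{te}, Lemmas 12.15 and 12.16). For $z\notin\R$ let
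$\psi^{\pm}(n,t)$ be the solutions which are square summable at $\pm\infty$, with
$\psi^{\pm}(0,0)=1$. Let $\Phi(n,t;z)$ be the solution with $\Phi(0,0)=0$ and
$a_{0}\Phi(-1,0)=1$. It is entire in $z$. With $f=\log|z-\cdot|$ set
\[
L_{z}(n,t)=h_{f(H)}(n,t)-Q(n,t)+t\operatorname{Re}z.
\]

\begin{lemma}
\label{la1}For $z\notin\R$, uniformly in $(n,t)$,
\[
\log|\psi^{\pm}|=\mp L_{z}+O(1),\qquad\log^{+}|\Phi|=|L_{z}|+O(1).
\]
For $z$ in a bounded subset of $\C$,
$\log|\Phi(n,t;z)|\le C(1+|n|+t)+|Q(n,0)|$, where $C$ depends only on $M$ and on
the subset.
\end{lemma}

\begin{proof}
First consider a finite lattice, and let $P$ be the projection onto the sites to
the left of $n$. At the leftmost site $\dot\psi=(z-b)\psi$. Hence, up to a
constant factor and an additive constant respectively,
\[
\psi^{-}(n,t)=e^{zt-Q(n,t)}\det\left((z-PH(t)P)|_{\operatorname{Ran}P}\right),
\qquad h_{f(H)}(n,t)=\tr Pf(H(t)).
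\]
Let $H'$ be $H(t)$ with $a_{n}$ replaced by $0$. The logarithm of the modulus of
the determinant is $\tr Pf(H')$. As $f$ is smooth on $\R$, the trace norm of
$f(H')-f(H(t))$ is bounded by a constant depending only on $z$ and $M$. This
proves the claim for $\psi^{-}$, uniformly in the size of the lattice.

Solutions of the truncated lattices converge entrywise to $H(t)$, and their
half-line Weyl functions converge too. These functions determine
$\psi^{-}(n)/\psi^{-}(n-1)$ and $\dot\psi^{-}/\psi^{-}$, so the claim holds on
$\Z$.

The product $\psi^{+}\psi^{-}$ is a constant multiple of the diagonal Green
function, whose modulus lies between two positive constants. This gives the claim
for $\psi^{+}$. The claim for $\Phi$ follows, since $\Phi$ is a nonzero multiple
of $\psi^{+}-\psi^{-}$.

Finally consider the vector $(\Phi(n),a_{n}\Phi(n-1))$. A step from $n-1$ to $n$,
or back, multiplies its norm by at most $C/a_{n}$. In time it obeys a linear
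equation with the bounded matrix
$\left(\begin{smallmatrix}z-b_{n}&-2\\2a_{n}^{2}&b_{n}-z\end{smallmatrix}\right)$.
Moving first in space and then in time gives the last bound.
\end{proof}

\subsection{Stationary solutions}

\begin{lemma}
\label{la2}In a limit state almost every solution is homogeneous, and every
coordinate $X$ has a density. The parameters are invariant under the shift and
the flow, and
\[
\wt\nu_{X}=\E_{\mathcal{I}}\,\rho_{X}(dE),\qquad
\wt r=\E_{\mathcal{I}}\log a_{0}.
\]
\end{lemma}

\begin{proof}
We have $\log a_{0}\in L^{1}(\mathbb{P})$. Apply the ergodic theorem for
$\Z\times\R$ to $b_{0}$, $\log a_{0}$, $\rho_{f(H)X}$ and $j_{f(H)X}$, with $f$
in a countable dense set. Almost surely the gradients of $h_{f(H)X}^{T}$ and
$Q^{T}$ converge as distributions to the corresponding conditional expectations.

The functions $h_{f(H)X}^{T}$ are uniformly Lipschitz and vanish at the origin,
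so they converge locally uniformly to linear functions. The inequality
$|\E_{\mathcal{I}}j_{f(H)}|\le2M\int|f|\,d\wt\nu$ provides $\wt v$.

The functions $Q^{T}-x\log M$ are nonincreasing in $x$ and uniformly Lipschitz in
$t$. They are locally bounded by Birkhoff's theorem. By Helly's theorem they have
limit points in $L_{loc}^{1}$, and these are affine with the prescribed gradient.
Monotonicity makes the convergence locally uniform, so the limit vanishes at the
origin and is unique.
\end{proof}

\end{document}
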